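\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ad}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Nrd}{Nrd}
\begin{document}
\title{Graphs of large chromatic number without short even cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1977 Spencer proved that the cycle-complete Ramsey number $r(C_\ell,K_t)$ is at least
$t^{1+1/(\ell-2)-o(1)}$. For even $\ell$, the published improvements of this probabilistic bound are only logarithmic.
We show that $r(C_\ell,K_t)\ge t^{1+16/(15\ell)-o(1)}$ for every even $\ell$, a polynomial
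improvement for all even $\ell\ge 34$. Consequently there are $k$-chromatic graphs on $k^{15s/8+1+o(1)}$ vertices
with no even cycle of length at most $2s$, where the probabilistic method gives $k^{2s-1+o(1)}$.
The proof combines an elementary theorem on groups acting on products of graphs with the Ramanujan property of a
unitary group, which we quote from the theory of automorphic forms.
\end{abstract}

\section{Introduction}

Forbidding a fixed subgraph in a graph of large chromatic number forces many cycle lengths.
Kostochka, Sudakov and Verstra\"ete~\cite{KSV} settled a conjecture of Erd\H os by finding
$\Omega(k^2\log k)$ consecutive cycle lengths in every triangle-free $k$-chromatic graph. More generally, they showed that in
a monotone class, a polynomial lower bound on the order of $k$-chromatic graphs yields that many consecutive lengths,
up to a constant factor. What remains is to decide how small a $k$-chromatic graph in the class can be.

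For $C_\ell$-free graphs this amounts to estimating the Ramsey number $r(C_\ell,K_t)$. For fixed even $\ell\ge4$ it is known that
\begin{equation}\label{known}
t^{1+\frac1{\ell-2}-o(1)}\le r(C_\ell,K_t)=O\bigl(t^{1+\frac2{\ell-2}}\bigr).
\end{equation}
The upper bound is in Erd\H os, Faudree, Rousseau and Schelp~\cite{EFRS}, and was improved by a logarithmic factor in~\cite{CLRZ}.
The lower bound is Spencer's~\cite{Sp} sharpening of the argument of Erd\H os~\cite{E}. It comes from a random graph in
which a typical edge lies in about one $\ell$-cycle. Bohman and Keevash~\cite{BK} and Mubayi and Verstra\"ete~\cite{MV} gained logarithmic factors.

For odd $\ell$, Spencer's exponent was increased in~\cite{MV,CMMV} when $\ell\in\{5,7\}$. For all larger odd $\ell$, Campos, Jenssen, Michelen, Pfender and
Sahasrabudhe~\cite{CJMPS} increased it by a term of order $\ell^{-2}$. These constructions are built from large complete
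bipartite graphs, so they cannot avoid an even cycle, and it is noted in~\cite{CJMPS} that the following is open.

\begin{problem}\label{prob}
Is there an even $\ell$ for which the exponent of the lower bound in \eqref{known} can be increased?
\end{problem}

\subsection{Main Result}

We answer Problem~\ref{prob} for all but finitely many even $\ell$.

\begin{theorem}\label{main}
Let $\ell\ge4$ be even and $\varepsilon>0$. For $t\ge t_0(\ell,\varepsilon)$, there is a graph with at least
$t^{1+\frac{16}{15\ell}-\varepsilon}$ vertices that has no even cycle of length at most $\ell$ and no independent set of size $t$.
\end{theorem}

This improves \eqref{known} for every even $\ell\ge34$. The gain in the exponent has order $1/\ell$, which is the order of
the whole gap in \eqref{known}. The proof has one deep input, Lemma~\ref{raman}, which we quote. It rests on the endoscopic
classification for unitary groups~\cite{Mok,KMSW}, whose status is described in Section~\ref{group}.

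\subsection{Groups acting on products}

We deduce Theorem~\ref{main} from a combinatorial statement that is independent of this input.
Let $T$ be the $(q+1)$-regular tree and let $m\ge2$ be a power of two. Let $B_1,\dots,B_{m-1}$ be regular bipartite graphs of finite degree, where
$B_j$ has parts $B_j^0$ and $B_j^1$. Suppose a group $\Delta$ acts by automorphisms on $T$ and on each $B_j$, preserving the parts of $B_j$.
For $a\in\{0,1\}^{m-1}$ put
\[ Y_a=V(T)\times B_1^{a_1}\times\dots\times B_{m-1}^{a_{m-1}}, \]
and let $X_a$ be the set of orbits of $\Delta$ on $Y_a$. Let $A$ and $A_j$ be the operators that average a function over the
neighbors in the coordinate $T$ and in the coordinate $B_j$, respectively. Thus $A$ acts on functions on $X_a$, while $A_j$ takes functions on $X_a$ to functions on
$X_{a'}$, where $a'$ is $a$ with its $j$th entry changed.

\begin{definition}
These data form an $(N,q,m,\ell)$-system if every $X_a$ has $N$ elements and the following hold.
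\begin{itemize}
\item[\rm(a)] On functions of mean zero, $\|A\|\le 2q^{-1/2}$ and $\|A_j\|\le q^{-1/(2m)}$ for all $j$.
\item[\rm(b)] Let $g\in\Delta$ and $y\in Y_a$. If the distance from $y$ to $gy$ in $T$ is even and at most $\ell$, and the distances
from $y$ to $gy$ in the graphs $B_j$ add up to at most $\ell m/2$, then $g=1$.
\end{itemize}
\end{definition}

\begin{theorem}\label{general}
For every even $\ell\ge4$ and every power of two $m\ge2$, there exists $q_0(\ell,m)$ with the following property. If there is an $(N,q,m,\ell)$-system with
$q\ge q_0$ and $N\le q^{2\ell}$, then some $N$-vertex graph has no even cycle of length at most $\ell$ and has independence number at most $Nq^{-1+1/m}$.
\end{theorem}

The eigenvalue bound for the tree alone would give independence number $O(Nq^{-1/2})$. The other coordinates supply nearly all of the remaining
factor $q^{-1/2}$. We use them through cubes whose corners are indexed by a Hadamard code, together with an inequality of Loomis--Whitney type.
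This device is taken from the work of Hsieh, Lubotzky, Mohanty, Reiner and Zhang~\cite{HLMRZ} on lossless expanders. The method of sampling vertices from a graph
with few independent sets is due to Alon and R\"odl~\cite{AR} and Mubayi and Verstra\"ete~\cite{MV}.

For Theorem~\ref{main} we construct systems with $N=\Theta(q^{15\ell/16+1})$. Our proof of (b) is a version, in degree four, of the girth argument of
Margulis~\cite{Mar} and Lubotzky, Phillips and Sarnak~\cite{LPS} for quaternion algebras.

\subsection{An application: cycle lengths}

By~\cite{KSV} and the upper bound in \eqref{known}, every $k$-chromatic $C_{2s}$-free graph has cycles of $\Omega(k^s)$ consecutive lengths.
Random graphs show that one cannot guarantee more than $k^{2s-1+o(1)}$ lengths. For $s\ge17$, the next theorem shows that they are not extremal.

\begin{theorem}\label{lengths}
Let $s\ge2$ and $\varepsilon>0$. For $k\ge k_0(s,\varepsilon)$, there is a $k$-chromatic graph with no even cycle of length at most $2s$
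whose order, and hence whose circumference, is at most $k^{\frac{15}{8}s+1+\varepsilon}$.
\end{theorem}

{\bf Notation and terminology.} We write $\alpha(G)$ for the independence number of $G$. Finite sets carry the uniform probability measure, and
norms of functions and operators are $L^2$ norms. Logarithms are natural. Implied constants may depend on $\ell$ and $m$.

\medskip

{\bf Organization.} Section~\ref{lemmas} contains three lemmas on systems, which are combined in Section~\ref{pfgeneral} to prove Theorem~\ref{general}.
In Section~\ref{pfmain} we construct the systems and prove Theorem~\ref{main}. Theorem~\ref{lengths} follows in Section~\ref{pflengths}.

\section{Lemmas}\label{lemmas}

In this section and the next, we fix an $(N,q,m,\ell)$-system with $N\le q^{2\ell}$ and $q$ large in terms of $\ell$ and $m$.
By (b), $\Delta$ acts freely on each $Y_a$. It follows that $A$ and the $A_j$ preserve means.

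\subsection{Cubes with all corners in small sets}

A {\em cube} is an element of $V(T)\times E(B_1)\times\dots\times E(B_{m-1})$. Its {\em $a$-corner} is the element of $Y_a$ obtained by replacing
the $j$th edge by its end in $B_j^{a_j}$, for every $j$. Let $\cC$ be the set of orbits of cubes, and let $\pi_a:\cC\to X_a$ be the $a$-corner map.
Since the action is free, the fiber of $\pi_a$ over the orbit of $y$ is in bijection with the product of the neighborhoods of $y$ in the graphs $B_j$.
In particular, all fibers have the same size.

Let $\cH\subset\{0,1\}^{m-1}$ be the punctured Hadamard code, whose words list the values of a linear form on the nonzero vectors of
$\mathbb F_2^{\log_2m}$. It has $m$ words, including $0$. Any two words differ in exactly $m/2$ entries, and each entry equals $1$ in exactly $m/2$ words.

We use Finner's inequality~\cite{Fin} in the following form. Suppose each of the events $F_1,F_2,\dots$ is determined by a given subset of a family of independent
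random variables, and each variable lies in exactly $w$ of these subsets. Then $\Pr(\bigcap F_i)\le\prod\Pr(F_i)^{1/w}$.

\begin{lemma}\label{cubes}
Let $\mu\ge q^{-1/2}$, and for each $a\in\cH$ let $U_a\subset X_a$ have size at most $\mu N$. Then a random $c\in\cC$ satisfies
$\pi_a(c)\in U_a$ for all $a\in\cH$ with probability at most $2\mu^{2-1/m}$.
\end{lemma}

\begin{proof}
For $a\in\cH\setminus\{0\}$ and $x\in X_0$, let $\varphi_a(x)$ be the probability that $\pi_a(c)\in U_a$ given $\pi_0(c)=x$.
The function $\varphi_a$ is obtained from $1_{U_a}$ by applying the $m/2$ operators $A_j$ with $a_j=1$. Splitting $1_{U_a}$ into its mean and a function of mean zero,
we get from (a) that
\[ \mathbb E\,\varphi_a^2\le\mu^2+\bigl(q^{-1/(2m)}\bigr)^{m}\mu\le2\mu^2. \]
Given $\pi_0(c)=x$, the $m-1$ edges of the cube are independent, and $\pi_a(c)$ depends only on those with $a_j=1$.
By Finner's inequality with $w=m/2$, and then H\"older's inequality with $m$ factors, the required probability is at most
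\[ \mathbb E\Bigl(1_{U_0}\prod_{a\ne0}\varphi_a^{2/m}\Bigr)\le\mu^{1/m}(2\mu^2)^{(m-1)/m}\le2\mu^{2-1/m}.\qedhere \]
\end{proof}

\subsection{Containers for independent sets}

Call $x,x'\in X_a$ {\em adjacent} if they have representatives that are adjacent in $T$ and agree in every $B_j$. We allow $x=x'$.
By (b), the $q+1$ neighbors of a point of $Y_a$ in the coordinate $T$ lie in different orbits. So every $x$ has exactly $q+1$ neighbors, $N>q$, and $A$ is the
normalized adjacency operator. A subset of $X_a$ is {\em independent} if no two distinct elements of it are adjacent.
The next proof follows Kleitman and Winston~\cite{KW}.

\begin{lemma}\label{cont}
There is a family $\mathcal U_a$ of at most $\exp(3(N/q)\log^2N)$ subsets of $X_a$, each of size at most $5N/\sqrt q$, such that every independent subset of $X_a$
lies in a member of $\mathcal U_a$.
\end{lemma}

\begin{proof}
If $U\subset X_a$ has density $u>4/\sqrt q$, then (a) gives $\langle1_U,A1_U\rangle\ge u^2-2q^{-1/2}u\ge u^2/2$. Hence some element of $U$ has at least
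$q|U|/(2N)$ neighbors in $U$.

Fix an ordering of $X_a$, and let $I$ be independent. Start with $U=X_a$ and $J=\emptyset$. While $|U|>4N/\sqrt q$, let $x$ be the first element of $U$ with the largest
number of neighbors in $U$. If $x\notin I$, remove $x$ from $U$. If $x\in I$, add $x$ to $J$, and remove $x$ and its neighbors from $U$.

Throughout, $I\subset J\cup U$. Each addition to $J$ multiplies $|U|$ by at most $1-q/(2N)$, so at the end
$|J|\le M:=\lceil(2N/q)\log N\rceil\le N/\sqrt q$. The final set $U$ is determined by $J$, because running the process with $J$ in place of $I$ gives the same steps.
There are at most $(N+1)^M$ choices of $J$, and the sets $J\cup U$ form the required family.
\end{proof}

\subsection{Links and even cycles}

Choose a cube representing $c\in\cC$. A {\em direction} at $c$ is one of the $q+1$ neighbors in $T$ of its first coordinate.
Since the action is free, the directions obtained from different representatives are canonically identified.

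A {\em link} from $c$ to $c'$ with label $a\in\cH$ is an orbit of pairs of cubes $(z,z')$, representing $c$ and $c'$, whose $a$-corners are adjacent in $T$ and
agree in every $B_j$. It {\em uses} the direction at $c$ that points to $z'$ and the direction at $c'$ that points to $z$. Such a link exists if and only if
$\pi_a(c)$ and $\pi_a(c')$ are adjacent. Moreover, $\pi_a(c')$ is determined by $c$, $a$ and the direction used at $c$.

\begin{lemma}\label{links}
Let $h$ be even with $2\le h\le\ell$, let $c_1,\dots,c_{h+1}\in\cC$ with $c_{h+1}=c_1$, and let $\lambda_i$ be a link from $c_i$ to $c_{i+1}$ for $1\le i\le h$.
Then for some $2\le i\le h$, the links $\lambda_{i-1}$ and $\lambda_i$ use the same direction at $c_i$.
\end{lemma}

\begin{proof}
Suppose not. Choose cubes $z_1,\dots,z_{h+1}$ successively so that $(z_i,z_{i+1})$ represents $\lambda_i$. Then $z_{h+1}=gz_1$ for some $g\in\Delta$.
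The first coordinates of the $z_i$ form a non-backtracking walk in $T$, whose ends are therefore at distance exactly $h$. In particular $g\ne1$.

Let $a^{(i)}$ be the label of $\lambda_i$, put $a^{(0)}=a^{(h)}$, and let $y$ be the $a^{(0)}$-corner of $z_1$. Then $gy$ is the $a^{(h)}$-corner of $z_{h+1}$.
Passing from the $a^{(i-1)}$-corner of $z_i$ to its $a^{(i)}$-corner takes one step in each of at most $m/2$ of the graphs $B_j$.
The $a^{(i)}$-corners of $z_i$ and $z_{i+1}$ agree in every $B_j$. So the distances from $y$ to $gy$ in the $B_j$ add up to at most $hm/2$. This contradicts (b).
\end{proof}

\section{Proof of Theorem \ref{general}}\label{pfgeneral}

Let $\rho=50q^{-1+1/(2m)}$ and $t_1=\lceil6\rho N\rceil$. Choose $c_1,\dots,c_N\in\cC$ independently and uniformly at random.

\smallskip

{\bf Claim.} {\em With positive probability, both of the following hold.
\begin{itemize}
\item[\rm(i)] For all $a\in\cH$ and $x\in X_a$, at most $\log N$ indices $i$ have $\pi_a(c_i)=x$.
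\item[\rm(ii)] For every choice of sets $U_a\in\mathcal U_a$, $a\in\cH$, fewer than $t_1$ indices $i$ have $\pi_a(c_i)\in U_a$ for all $a\in\cH$.
\end{itemize}}

Each $\pi_a(c_i)$ is uniform on $X_a$, so (i) fails with probability at most $mN/\lceil\log N\rceil!=o(1)$ as $q\to\infty$.
For (ii), fix the sets $U_a$. By Lemma~\ref{cubes} with $\mu=5/\sqrt q$, each index has the stated property with probability at most $\rho$. So at least $t_1$ indices have it
with probability at most $\binom N{t_1}\rho^{t_1}\le2^{-t_1}$. By Lemma~\ref{cont}, there are at most $\exp(3m(N/q)\log^2N)$ choices of the sets.
Since $t_1\ge(N/q)q^{1/(2m)}$ and $\log N\le2\ell\log q$, a union bound proves the claim.

\medskip

Fix $c_1,\dots,c_N$ as in the claim. Let $G_0$ be the graph on $\{1,\dots,N\}$ in which distinct $i,i'$ are adjacent when there is a link from $c_i$ to $c_{i'}$.
If $I$ is independent in $G_0$, then for every $a\in\cH$ the set $\{\pi_a(c_i):i\in I\}$ is independent in $X_a$, and so lies in a member of $\mathcal U_a$.
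Hence $\alpha(G_0)<t_1$ by (ii).

Next we remove the short even cycles. Fix one link for each edge of $G_0$. A {\em slot} is a pair consisting of a vertex $i$ and a direction at $c_i$, so every edge occupies two slots, one at
each end. A slot and a label $a$ determine the $a$-corner of the other end. By (i), each slot is therefore occupied by at most $K:=\lceil m\log N\rceil$ edges.
Let each slot, independently, select at most one of these edges, each with probability $1/K$. Let $G$ consist of the edges selected by both of their slots.
Two edges of $G$ at a common vertex use different directions there. By Lemma~\ref{links}, $G$ has no even cycle of length at most $\ell$.

It remains to bound $\alpha(G)$. Let $t=\lceil16K^3t_1\log N\rceil$. By Tur\'an's theorem, any $t$ vertices span at least $t^2/(4t_1)$ edges of $G_0$.
Among these we can greedily find at least $t^2/(8Kt_1)$ edges, no two sharing a slot. They belong to $G$ independently, each with probability $K^{-2}$.
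So the $t$ vertices are independent in $G$ with probability at most
\[ \exp\Bigl(-\frac{t^2}{8K^3t_1}\Bigr)\le N^{-2t}. \]
There are at most $N^t$ sets of $t$ vertices, so for some choice of $G$ we have $\alpha(G)<t$.
Finally, $t=O(Nq^{-1+1/(2m)}\log^4N)$, which is at most $Nq^{-1+1/m}$ for large $q$. \qed

\section{Proof of Theorem \ref{main}}\label{pfmain}

Fix $\ell$ and $m$. Let $p\equiv3\pmod4$ be a large prime and put $q=p^3$. By the prime number theorem for progressions, we can choose distinct primes
$p_1,\dots,p_{m-1},f$, all congruent to $1$ modulo $4$ and larger than $5$, with
\begin{equation}\label{primes}
3p^{1/m}\le p_j\le6p^{1/m},\qquad F<f\le2F,\qquad\text{where } F=2\cdot6^{\ell m/16}p^{3\ell/16}.
\end{equation}
In $E=\Q(i)$, the prime $p$ is inert, while $5$, $f$ and the $p_j$ split. We write $E_v=E\otimes\Q_v$, and $\Ad$ for the adeles of $\Q$.

\subsection{A unitary group}\label{group}

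The inner forms of a unitary group in four variables can be prescribed locally, subject only to the condition that their local invariants in $\Z/2\Z$ add up to zero;
see Clozel~\cite[\S2]{Clo}. The invariant is $0$ for the compact real form and for quasi-split forms. It is $1$ for a division algebra at a split prime and for the
non-quasi-split form at an inert prime. So there is a central division algebra $D$ of degree $4$ over $E$, with an involution $*$ that induces complex conjugation on $E$, such that the
simply connected $\Q$-group
\[ \bG=\{g\in D: gg^*=1,\ \Nrd g=1\} \]
has the following local forms. Here $\Nrd$ is the reduced norm.
\begin{itemize}
\item $\bG(\R)$ is the compact group $SU(4)$.
\item $\bG(\Q_5)$ is the compact group of norm one elements of a division algebra of degree $4$ over $\Q_5$.
\item $\bG(\Q_p)=SU(V)$, where $V$ is the four-dimensional Hermitian space over $E_p$ of Witt index one.
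\item $\bG$ is quasi-split at every other prime.
\end{itemize}
We quote the Ramanujan property of $\bG$. Groups of this kind are used to build Ramanujan complexes by Dalal, M\'inguez and Zou~\cite{DMZ}.

\begin{lemma}[from \cite{Mok,KMSW,Car}]\label{raman}
Let $\sigma$ be an irreducible subrepresentation of $L^2(\bG(\Q)\backslash\bG(\Ad))$ that is orthogonal to the constants and on which $\bG(\R)$ and $\bG(\Q_5)$ act trivially.
Then $\sigma_v$ is tempered for every prime $v$.
\end{lemma}

We recall how the cited results combine to give this statement. The representation $\sigma$ occurs in the restriction of an automorphic representation $\tilde\sigma$ of the
full unitary group of $(D,*)$ that is one-dimensional at $\infty$ and at $5$. Because of the division algebra at $5$, the stable trace formula has no proper endoscopic terms.
So by Mok's stable multiplicity formula~\cite{Mok}, $\tilde\sigma$ occurs in the transfer of the stable character of a global Arthur parameter $\psi$.
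Since $\tilde\sigma_5$ is one-dimensional, the Jacquet--Langlands correspondence~\cite{Bad} forces $\psi_5$ to be a twist of the trivial or the Steinberg
representation of $GL_4(\Q_5)$. In the first case $\tilde\sigma$ is one-dimensional, so $\sigma$ consists of constants. In the second case $\psi$ is a cuspidal, cohomological,
conjugate self-dual representation of $GL_4$ over $E$, and is tempered at all finite places~\cite{Car}. Finally, on every inner form, the transfer of the stable character of a tempered local parameter
is a combination of tempered characters~\cite{KMSW}.

The classification in~\cite{Mok,KMSW} relies on the twisted weighted fundamental lemma, a complete proof of which has, to our knowledge, not yet appeared in print.
Like other applications of the classification, Theorems~\ref{main} and~\ref{lengths} inherit this dependence. It enters only through Lemma~\ref{raman}.

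\subsection{The action}

For a lattice $L\subset V$, let $L^\vee$ be its dual. The vertices of the Bruhat--Tits tree $T$ of $SU(V)$ are the lattices $L$ with $pL^\vee\subset L\subset L^\vee$, and
its edges are the proper inclusions; see~\cite{Tits,VW}. The {\em type} of $L$ is the length of $L^\vee/L$, which is $1$ or $3$. Adjacent lattices have different types, and the quotient
of the larger by the smaller has length one. The neighbors of a vertex correspond to the $p^3+1$ isotropic lines of a three-dimensional Hermitian space over $\mathbb F_{p^2}$, so $T$ is $(q+1)$-regular.
The group $SU(V)$ is transitive on the vertices of each type.

For each prime $v\ne5,p$, identify $\bG(\Q_v)$ with $SL_4(\Q_v)$ if $v$ splits, and otherwise with the special unitary group of the form
$\left(\begin{smallmatrix}0&I\\I&0\end{smallmatrix}\right)$ over $E_v$. We do this so that, for almost all $v$, the integral matrices correspond to a fixed order of $D$.
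For $v\ne5,p,f$, let $K_v$ be the subgroup of integral matrices. Let $K_f$ be the subgroup of $SL_4(\Z_f)$ of matrices congruent to $1$ modulo $f$, and let $K_5=\bG(\Q_5)$. Put
\[ \Gamma=\{g\in\bG(\Q): g\in K_v\text{ for all primes }v\notin\{p,p_1,\dots,p_{m-1}\}\}. \]
Let $B_j^0$ be the set of lattices in $\Q_{p_j}^4$ with the same volume as $\Z_{p_j}^4$, and let $B_j^1$ be the set of those with $p_j$ times this volume. Join two lattices if one contains the other.
The resulting graph $B_j$ is regular of degree $p_j^3+p_j^2+p_j+1$, and $SL_4(\Q_{p_j})$ is transitive on each part.

The group $\Gamma$ acts on $T$ and on each $B_j$. It preserves types in $T$, so its quotients are bipartite. To meet condition (a), we adjoin an element that exchanges the types.

\begin{lemma}\label{polarity}
There is $\gamma\in D$ with $\gamma\gamma^*=p$ and $\Nrd\gamma=p^2$ such that $\gamma$ normalizes $\Gamma$ and $\gamma^2/p\in\Gamma$.
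\end{lemma}

\begin{proof}
The variety $Z$ defined by $zz^*=p$ and $\Nrd z=p^2$ is a torsor under $\bG$ with the real point $\sqrt p$. By the Hasse principle for simply connected groups~\cite[Theorem 6.6]{PR},
it has a rational point $\gamma_0$.

For every prime $v\ne p$, there is $\gamma_v\in Z(\Q_v)$ that normalizes $K_v$ and satisfies $\gamma_v^2=p$. For $v\ne5$, take the block diagonal matrix with blocks $J$ and $J^{\mathsf T}$, where
$J=\left(\begin{smallmatrix}0&p\\1&0\end{smallmatrix}\right)$. For $v=5$, take a square root of $p$ in the local division algebra. Here, at a split prime, a point of $Z$ is specified by one of its two
components, which may be any element of reduced norm $p^2$.

For almost all $v$ we have $\gamma_0^{-1}\gamma_v\in K_v$. Since $\bG(\Q_p)$ is not compact, strong approximation~\cite[Theorem 7.12]{PR} gives $g\in\bG(\Q)$ such that
$\gamma=\gamma_0g$ lies in $\gamma_vK_v$ for all $v\ne p$. Then $\gamma$ normalizes each of these $K_v$, and $\gamma^2/p$ lies in $\bG(\Q)$ and in each of them.
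\end{proof}

Let $\Delta$ be the group generated by $\Gamma$ and $\gamma$, modulo the powers of $p$. It contains $\Gamma$ with index two.
Let $\gamma$ act on $T$ by $L\mapsto\gamma L^\vee$. Since $(\gamma L^\vee)^\vee=p^{-1}\gamma L$, this is an automorphism of $T$ that exchanges the types, and its square is the action of $\gamma^2/p$.
At $p_j$, both $p$ and the determinant of $\gamma$ are units, so $p$ acts trivially on $B_j$ and $\gamma$ preserves its parts.
Thus $\Delta$ acts on $T$ and on the $B_j$, and $\Gamma$ is the subgroup that preserves types in $T$.

\subsection{Elements of small displacement}

Condition (b) comes from the reduced norm of $g-1$.

\begin{lemma}\label{norm}
Suppose $g\in\Gamma\setminus\{1\}$ moves some vertex of $T$ by distance $2u$ and, for each $j$, some vertex of $B_j$ by distance $2u_j$. Then
\[ f^4\le16\,p^u\prod_jp_j^{u_j}. \]
\end{lemma}

\begin{proof}
Let $n=\Nrd(g-1)$. Since $D$ is a division algebra, $n\ne0$. Also
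\[ \bar n=\Nrd(g^{-1}-1)=\Nrd(-g^{-1})\,n=n, \]
so $n\in\Q$. As $g\in SU(4)$, we have $|n|\le16$. At a prime $v\notin\{p,p_1,\dots,p_{m-1}\}$, the element $g$ lies in a compact group, so $n\in\Z_v$.
Moreover $g\equiv1\pmod f$, so $n\in f^4\Z_f$.

Let $L=L_0,L_1,\dots,L_{2u}=gL$ be a path in $T$. Exactly $u$ of its steps enlarge the lattice, each by a quotient of length one. Hence
$(L_0+\dots+L_{2u})/L$ has length at most $u$. Since $(g-1)L\subset L+gL$, the determinant $n$ of $g-1$ on $V$ has $p$-adic valuation at least $-u$.
The same argument in $B_j$ shows that $n$ has $p_j$-adic valuation at least $-u_j$.
Therefore $n\,p^u\prod_jp_j^{u_j}$ is a nonzero integer divisible by $f^4$.
\end{proof}

{\bf Proof of Theorem \ref{main}.} We check that these data form an $(N,q,m,\ell)$-system with $N=\Theta(q^{15\ell/16+1})$.

First let $g$ be as in (b). It moves a vertex of $T$ by an even distance, so $g\in\Gamma$. In the notation of Lemma~\ref{norm}, we have $u\le\ell/2$ and $\sum_ju_j\le\ell m/4$.
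If $g\ne1$, then \eqref{primes} gives
\[ f^4\le16\,p^{\ell/2}(6p^{1/m})^{\ell m/4}=F^4, \]
a contradiction. This proves (b), and in particular the action on each $Y_a$ is free.

Next we count orbits. Split $Y_a$ into two halves according to the type of the first coordinate. The element $\gamma$ exchanges the halves, so $X_a$ is in bijection with the set of
$\Gamma$-orbits on either half. By strong approximation, this set is
\[ \bG(\Q)\backslash\bG(\Ad)/\bG(\R)\textstyle\prod_vK_v, \]
where at $p$ and the $p_j$ we now take $K_v$ to be the stabilizer of a vertex of the relevant type or part. As the action is free, its size is given by Prasad's volume formula~\cite{Pra}.
The only local factors that vary with our choices are $(p^4-1)/(p+1)$ at $p$ and $|SL_4(\mathbb F_f)|$ at $f$. So all $X_a$ have the same size
\[ N=\Theta(p^3f^{15})=\Theta(p^{3+45\ell/16})=\Theta(q^{15\ell/16+1}). \]

Finally we prove (a). A function of mean zero on $X_a$ gives, on each half, an automorphic form that is orthogonal to the constants and invariant under $\bG(\R)$ and $\bG(\Q_5)$.
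By Lemma~\ref{raman}, it lies in a sum of representations that are tempered at $p$ and at the $p_j$. On tempered representations, the adjacency operators of $T$ and $B_j$ have norm at most their
norms on $\ell^2(T)$ and $\ell^2(B_j)$. These are $2\sqrt q$ and $4p_j^{3/2}$; see~\cite{LSV} for the latter. Dividing by the degrees and using \eqref{primes}, we obtain
\[ \|A\|\le2q^{-1/2},\qquad\|A_j\|\le4p_j^{-3/2}\le4\cdot3^{-3/2}p^{-3/(2m)}\le q^{-1/(2m)}. \]

For large $p$ we have $N\le q^{2\ell}$. So Theorem~\ref{general} gives a graph with $\Theta(q^{15\ell/16+1})$ vertices, no even cycle of length at most $\ell$, and independence number
$O(q^{15\ell/16+1/m})$. Given a large $t$, choose $p\equiv3\pmod4$ so that this last bound is less than $t$ and within a constant factor of $t$.
The graph then has $\Omega(t^{\kappa})$ vertices, where
\[ \kappa=\frac{15\ell/16+1}{15\ell/16+1/m}. \]
For $m$ large in terms of $\ell$ and $\varepsilon$, we have $\kappa>1+\frac{16}{15\ell}-\varepsilon$, and the theorem follows. \qed

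\section{Proof of Theorem \ref{lengths}}\label{pflengths}

Let $t=\lfloor k^{15s/8+\varepsilon}\rfloor$. Choose $\delta>0$ so small that $(\frac8{15s}-\delta)(\frac{15s}8+\varepsilon)>1$.
For large $k$, Theorem~\ref{main} with $\ell=2s$ gives a graph with at least $t^{1+8/(15s)-\delta}\ge kt$ vertices, no even cycle of length at most $2s$, and independence number less than $t$.
Any $kt$ of its vertices induce a graph of chromatic number greater than $k$. Deleting vertices one at a time, we reach a $k$-chromatic graph of order at most $kt\le k^{15s/8+1+\varepsilon}$. \qed

\section{Concluding remarks}

$\bullet$ Lemma~\ref{norm} says nothing about the coset $\gamma\Gamma$, so our graphs may contain odd cycles shorter than $\ell$. For this reason we do not improve the probabilistic
bound $k^{\ell-1+o(1)}$ on the order of $k$-chromatic graphs of girth greater than $\ell$. We expect that it too can be improved.

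\begin{conj}
There is $c<1$ such that for all large $\ell$ and $k\ge k_0(\ell)$, some $k$-chromatic graph of girth greater than $\ell$ has at most $k^{c\ell}$ vertices.
\end{conj}

$\bullet$ The constant $15/16$ is the product of $5/8$ and $3/2$. If only the tree mattered, then in Lemma~\ref{norm} it would suffice to take $f^4\approx q^{\ell/6}$, so that $f^{15}\approx q^{5\ell/8}$.
The coordinates $B_j$ multiply these exponents by $3/2$. For the quaternion algebras of~\cite{LPS,Mar}, the first factor is $3/4$ and the product exceeds $1$.

\medskip

$\bullet$ Theorem~\ref{main} gives nothing new for $\ell\le32$, and it leaves open the true exponent of $r(C_\ell,K_t)$ for every even $\ell$.

\end{document}
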